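\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\rs}{\mathfrak r}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Orthonormal bases of curvelets]{Orthonormal bases of curvelets and a torsion valued index pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

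\begin{document}

\begin{abstract}
We determine the dimensions $d$ in which $L^2(\R^d)$ has an orthonormal basis of curvelets, in the sense of parabolic molecules. Such a basis exists if and only if $d$ is odd, and it can be chosen real valued if and only if $d\equiv 1$ mod $4$. In the other cases there is not even a Riesz basis. In particular there is no basis of curvelets or shearlets in the plane, and no real one in $\R^3$. For even $d$ the obstruction is a Fredholm index. For $d\equiv3$ mod $4$ this index vanishes, and the obstruction is a secondary, $\Z_2$-valued pairing of the kind which classifies topological insulators. The bases are obtained from a Dirac operator on a tube domain, which has an extra chiral symmetry when $d$ is odd.
\end{abstract}

\maketitle

\section{Introduction}

Curvelets \cite{CD} (see also \cite{Smith}) and shearlets \cite{KL} refine wavelets by giving each element a direction. An element of scale $s$ lives on a plate of thickness $s^{-1}$ and diameter $s^{-1/2}$, and its Fourier transform is concentrated near the line normal to the plate. This parabolic scaling makes the systems efficient for images with edges and for wave propagation. In contrast to wavelets, the well localised systems of this type which have been constructed are redundant frames. Whether the redundancy can be removed, that is, whether there is an orthonormal basis of curvelets, is a long-standing question, see for instance the survey \cite{MP}. We answer it here in every dimension.

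Orthonormal bases are available if one gives up spatial decay \cite{GLLWW}, or if each element may oscillate in several directions at once, as in tensor product constructions \cite{DY}. The negative results known to us concern particular architectures: scaling functions for shearlets \cite{Houska} and critically sampled directional filter banks \cite{Durand,YD}. Two related obstructions are Auscher's theorem that the Hardy space on the line has no regular wavelet basis \cite{Auscher}, and the Balian--Low theorem of Gr\"ochenig and Malinnikova for uniform cells in phase space \cite{GM}. Neither applies to curvelets. To be independent of any architecture we work with the molecules of \cite{GK,GKKS,FS}, which are defined by size and smoothness estimates alone and include the curvelet and cone-adapted shearlet systems.

Our approach comes from solid state physics, where an index prevents the existence of localised Wannier bases \cite{HL,LT}. In the presence of time reversal symmetry the integer index may vanish while an obstruction of order two survives \cite{SV}. Kellendonk \cite{Kel} showed how to detect such classes. One trivialises the class in a larger algebra, evaluates the primary invariant on the trivialisation, and divides by the ambiguity of this choice. He also related the vanishing of the complexified class to the existence of an extra, imaginary chiral symmetry. We use no theorem of \cite{Kel}, but we present our mod $2$ index in this pattern, and the symmetry in our construction resembles his. Complex conjugation on $L^2(\R^d)$ plays the role of time reversal, and the frequencies $\xi$ and $-\xi$, which a curvelet does not distinguish, play the role of the two spin sectors. Their indices add up if $d$ is even and cancel if $d$ is odd.

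The outcome is the following, for any order $m\geq d+2$. The space $L^2(\R^d)$ has an orthonormal basis of parabolic molecules of order $m$ if and only if $d$ is odd. It has one which consists of real valued functions if and only if $d\equiv1$ mod $4$ (Theorems~\ref{thm-no} and~\ref{thm-yes}). In the excluded cases there is no Riesz basis either, and the same holds for every other anisotropic scaling $s^{-1}\times s^{-\alpha}$ with $0<\alpha<1$. So the question has a negative answer in the plane. In $\R^3$ the answer depends on the field of scalars.

The bases which we construct depend on $m$. We do not know whether they can be chosen to be of all orders at once, or to be generated from finitely many mother functions.

\bigskip

Section~\ref{sec-prel} fixes the notion of molecule and recalls the index theorem in the form we need. In Section~\ref{sec-diag} we show that a basis of molecules diagonalises, up to compact operators, all pseudodifferential operators with even symbol. Section~\ref{sec-tor} introduces the torsion valued pairing and derives the obstructions. Section~\ref{sec-ex}, which is independent of the preceding two, contains the construction of the bases. We end with a table of the results.

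\section{Preliminaries}\label{sec-prel}

Throughout $d\geq2$, $\jp{\xi}=(1+|\xi|^2)^{1/2}$, and $\hat\psi$ is the unitary Fourier transform of $\psi$. The constants in $\lesssim$ and $\approx$ never depend on scale, direction or position.

\subsection{Molecules}
Let $0<\alpha<1$ and let $\PP$ be the space of lines through $0$ in $\R^d$. We write $p_\ell$ for the orthogonal projection onto $\ell\in\PP$. The metric $\delta(\ell,\ell')=\|p_\ell-p_{\ell'}\|$ is the sine of the angle between the lines. A \emph{parameter} is a triple $\pi=(s,\ell,x)\in[1,\infty)\times\PP\times\R^d$. We associate to it
$$A=A_{s,\ell}=s\,p_\ell+s^\alpha(1-p_\ell),\qquad \tau(\zeta)=\min\{1,\jp{A\zeta}/s\}.$$
The function $\tau$ is $1$-Lipschitz. The \emph{profile} of $\psi\in L^2(\R^d)$ at $\pi$ is
$$h(\zeta)=(\det A)^{1/2}e^{ix\cdot A\zeta}\,\hat\psi(A\zeta),$$
and we set
$$\|\psi\|_{m,\pi}=\max_{|\beta|\leq m}\ \sup_\zeta\ \tau(\zeta)^{-m}\jp{\zeta}^m|\partial^\beta h(\zeta)|.$$

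\begin{definition}
A family $(\psi_n)$ is a system of $\alpha$-molecules of order $m$ if there are parameters $\pi_n=(s_n,\ell_n,x_n)$ with $\sup_n\|\psi_n\|_{m,\pi_n}<\infty$. For $\alpha=\frac12$ we speak of parabolic molecules.
\end{definition}

This is the definition of \cite{GK,GKKS,FS}, with the orders of spatial decay, of vanishing moments and of smoothness all equal to $m$. Nothing is assumed about the distribution of the parameters. It is shown in those articles that curvelets and band limited cone-adapted shearlets are parabolic molecules of every order. Compactly supported shearlets are parabolic molecules of an order determined by the smoothness and the moments of their generators.

\begin{lemma}\label{lem-change}
Let $\pi,\pi'$ be parameters such that $s/s'$, $s'/s$, $\|A^{-1}A'\|$, $\|A'^{-1}A\|$ and $|A(x'-x)|$ are at most $M$. Then $\|\psi\|_{m,\pi'}\leq C\|\psi\|_{m,\pi}$, where $C$ depends only on $M$, $m$ and $d$.
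\end{lemma}
\begin{proof}
With $B=A^{-1}A'$ the profiles are related by
$$h'(\zeta)=(\det B)^{1/2}e^{iA(x'-x)\cdot B\zeta}h(B\zeta),$$
and $\tau'(\zeta)$ is comparable to $\tau(B\zeta)$.
\end{proof}

\subsection{Symbols and their index}
Let $\Qq$ be the Calkin algebra of $L^2(\R^d)\otimes\C^N$. For $f\in C_0(\R^d)$ and $g\in C(S^{d-1})$ let $M_f$ be multiplication by $f$, and let $R_g$ be the Fourier multiplier with symbol $g(\xi/|\xi|)$. These operators commute modulo compact operators, and $f\otimes g\mapsto M_fR_g$ extends to a $*$-homomorphism
$$\Op:C_0(\R^d\times S^{d-1},M_N(\C))\to\Qq,$$
see \cite[Sect.~2.8]{HR}. We extend it unitally. A symbol $a$ is \emph{even} if it equals $\check a(x,\omega):=a(x,-\omega)$. Even symbols are functions on $\R^d\times\PP$.

The transpose of an operator is $T^t=CT^*C$, where $C$ is complex conjugation. Since $M_f^t=M_f$ and $R_g^t=R_{\check g}$, we have
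\begin{equation}\label{eq-transp}
\Op(a)^t=\Op(\check a^{\,t}).
\end{equation}

We need one special case of the index theorem \cite{AS1}. Let $N\geq d$ and let $O\subset\R^d\times S^{d-1}$ be an open ball. Let $u$ be a unitary symbol which equals $1$ outside a compact subset of $O$ and represents a generator of $\pi_{2d-1}(U(N))\cong\Z$. Then
\begin{equation}\label{eq-AS}
\Ind\Op(u)=\pm1 .
\end{equation}

\section{Bases of molecules and even symbols}\label{sec-diag}

In this section $(\psi_n)$ is a Riesz basis of $L^2(\R^d)$ which is a system of $\alpha$-molecules of order $m=d+2$. Thus the synthesis operator $S:\ell^2\to L^2(\R^d)$, $Sc=\sum c_n\psi_n$, is bounded and invertible.

\subsection{Normalisation of the parameters}
For $j\geq0$ choose a maximal $2^{-j(1-\alpha)}$-separated subset $\PP_j$ of $\PP$. If $\delta(\ell,\ell')\leq s^{\alpha-1}$ then $\|A_{s,\ell}-A_{s,\ell'}\|\leq s^\alpha$, and hence $\|A_{s,\ell}^{-1}A_{s,\ell'}\|\leq2$. By Lemma~\ref{lem-change} we may therefore assume that for each $n$ there is a $j$ with $s_n=2^j$ and $\ell_n\in\PP_j$. Let $I_{j,\ell}$ be the set of $n$ with $s_n=2^j$ and $\ell_n=\ell$. For such $n$ put $y_n=A_{2^j,\ell}\,x_n$.

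\begin{lemma}\label{lem-sep}
The number of $n\in I_{j,\ell}$ for which $y_n$ lies in a given ball of radius $1$ is bounded, independently of $j$, $\ell$ and the ball.
\end{lemma}
\begin{proof}
Let $y$ be the centre of the ball and $h_n$ the profile of $\psi_n$ at $\pi_n$. One and the same unitary sends all the $\psi_n$ in question to the functions $e^{-i(y_n-y)\cdot\zeta}h_n(\zeta)$. These functions and their first derivatives are bounded by a fixed multiple of $\jp\zeta^{-m}$, so they lie in a fixed compact subset of $L^2$. On the other hand the mutual distances of the elements of a Riesz basis are bounded below.
\end{proof}

Majorising the indicator function of a ball by a Gaussian and applying Schur's test, we obtain
\begin{equation}\label{eq-sieve}
\int_{|\zeta-u|\leq1}\Big|\sum_{n\in I_{j,\ell}}a_ne^{-iy_n\cdot\zeta}\Big|^2d\zeta\lesssim\sum_n|a_n|^2\qquad\text{for all }u\in\R^d.
\end{equation}

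\subsection{An estimate at a single scale}
Fix $s=2^j$. For $\ell\in\PP_j$ put
$$\lambda_\ell(\xi)=\jp\zeta/\tau(\zeta)\geq1,\qquad \zeta=A_{s,\ell}^{-1}\xi .$$
We claim that for $\xi\neq0$
\begin{equation}\label{eq-angle}
\delta(\R\xi,\ell)\leq\sqrt2\,s^{\alpha-1}\lambda_\ell(\xi).
\end{equation}
If $|\xi|\geq1$ this follows from $|\zeta|\geq s^{-\alpha}|\xi|\,\delta(\R\xi,\ell)$ and $s\tau\leq\sqrt2|\xi|$. If $|\xi|<1$ then $s\tau\leq\sqrt2$ and the right hand side is at least $1$. Since $\PP_j$ is an $s^{\alpha-1}$-separated subset of a compact manifold of dimension $d-1$, it follows that
\begin{equation}\label{eq-sum}
\sum_{\ell\in\PP_j}\lambda_\ell(\xi)^{-d}\lesssim\sum_{\ell\in\PP_j}\big(1+s^{1-\alpha}\delta(\R\xi,\ell)\big)^{-d}\lesssim1 .
\end{equation}

\begin{lemma}\label{lem-scale}
For the indices $n$ of scale $2^j$ let $\phi_n$ be functions whose profiles $g_n$ at $\pi_n$ satisfy $|\partial^\beta g_n(\zeta)|\leq\tau(\zeta)^m\jp\zeta^{-m}$ for $|\beta|\leq m-1$. Let $c$ be a finitely supported sequence and $F_\ell=\sum_{n\in I_{j,\ell}}c_n\phi_n$. Then
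$$\Big\|\sum_{\ell\in\PP_j}\lambda_\ell\,|\hat F_\ell|\Big\|_{L^2}\lesssim\|c\|_{\ell^2}.$$
\end{lemma}
\begin{proof}
By \eqref{eq-sum} and the Cauchy--Schwarz inequality it suffices to show, for each $\ell$, that
$$\int\lambda_\ell^{d+2}|\hat F_\ell|^2d\xi\lesssim\sum_{n\in I_{j,\ell}}|c_n|^2 .$$
Let $G(\zeta,u)=\sum_{n\in I_{j,\ell}}c_ne^{-iy_n\cdot\zeta}g_n(u)$. The left hand side equals
$$\int(\jp\zeta/\tau(\zeta))^{d+2}|G(\zeta,\zeta)|^2d\zeta.$$
As $m-1>d/2$, Sobolev's inequality on the ball of radius $\tau(\zeta)/2$ gives
$$|G(\zeta,\zeta)|^2\lesssim\tau(\zeta)^{-d}\sum_{|\beta|\leq m-1}\int_{|u-\zeta|\leq\tau(\zeta)/2}|\partial_u^\beta G(\zeta,u)|^2du .$$
On this ball $\tau(u)\approx\tau(\zeta)$ and $\jp u\approx\jp\zeta$. We exchange the integrals and apply \eqref{eq-sieve}. This bounds the left hand side by a multiple of
$$\sum_{n\in I_{j,\ell}}|c_n|^2\int\tau(u)^{2m-2d-2}\jp u^{d+2-2m}du ,$$
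and the last integral is at most $\int\jp u^{-d-2}du$.
\end{proof}

\subsection{Diagonalisation}
For an even symbol $a$ let $\diag(a)$ be the diagonal operator with entries $a(x_n,\ell_n)$.

\begin{prop}\label{prop-diag}
Let $U=S|S|^{-1}$. For every even symbol $a$ we have $U^*\Op(a)U=\diag(a)$ modulo compact operators.
\end{prop}
\begin{proof}
Let $f\in C_c^\infty(\R^d)$, $g\in C^\infty(\PP)$, and let $\Pi_j$ be the projection of $\ell^2$ onto the indices of scale $2^j$. We have
\begin{equation}\label{eq-split}
M_fR_gS-S\diag(f\otimes g)=M_f\big(R_gS-S\diag(g)\big)+\big(M_fS-S\diag(f)\big)\diag(g).
\end{equation}

By \eqref{eq-angle}, $|g(\R\xi)-g(\ell)|\lesssim2^{-j(1-\alpha)}\lambda_\ell(\xi)$. So Lemma~\ref{lem-scale} gives
$$\|(R_gS-S\diag(g))\Pi_j\|\lesssim2^{-j(1-\alpha)}.$$

For $\eta\in\R^d$ the function $(e^{i\eta\cdot x}-e^{i\eta\cdot x_n})\psi_n$ has, up to a phase, the profile $h_n(\zeta-A^{-1}\eta)-h_n(\zeta)$. We have $|A^{-1}\eta|\leq2^{-j\alpha}|\eta|$. Along the segment from $\zeta$ to $\zeta-A^{-1}\eta$ the functions $\tau$ and $\jp\cdot^{-1}$ grow at most by a factor $\lesssim\jp\eta$. By the mean value theorem this profile satisfies the hypothesis of Lemma~\ref{lem-scale} up to a factor $\lesssim2^{-j\alpha}\jp\eta^{2m+1}$. Integration against $\hat f(\eta)$ gives
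$$\|(M_fS-S\diag(f))\Pi_j\|\lesssim2^{-j\alpha}.$$

Hence \eqref{eq-split} is the norm convergent sum of its products with the $\Pi_j$. Each product is compact. Indeed, $\diag(f)\Pi_j$ has finite rank by Lemma~\ref{lem-sep}. Moreover $\jp\xi\lesssim2^j\lambda_\ell(\xi)$, so $S\Pi_j$ maps $\ell^2$ boundedly into the Sobolev space $H^1$, and $M_f:H^1\to L^2$ is compact.

By density, $\Op(a)S=S\diag(a)$ modulo compact operators for all even $a$. Taking adjoints we see that $S^*S$, and hence $|S|^{-1}$, commutes with $\diag(a)$ modulo compact operators. The claim follows.
\end{proof}

\section{A torsion valued pairing}\label{sec-tor}

By Proposition~\ref{prop-diag}, a basis of molecules forces every invertible even symbol to have index zero. In odd dimensions this is no restriction, and we need a secondary invariant.

\subsection{General construction}
Let $J$ be a real orthogonal $N\times N$ matrix with $J^t=\pm J$, and put $T^\sharp=J^{-1}T^tJ$. This is a linear involution of $\Qq$ which reverses products, and $\Ind T^\sharp=-\Ind T$. An invertible $c\in\Qq$ with $c^\sharp=c$ therefore has index zero.

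We regard a factorisation $c=tt^\sharp$ with invertible $t$ as a trivialisation of $c$ by an element which need not have the symmetry. Following the pattern of \cite{Kel}, we evaluate the index on the trivialisation and divide by the ambiguity. If $tt^\sharp=t't'^\sharp$ then $r=t'^{-1}t$ satisfies $rr^\sharp=1$, so the ambiguity consists of the indices of such $r$.

\begin{lemma}\label{lem-Kramers}
Suppose that $J^t=-J$. If $r\in\Qq$ is invertible and $rr^\sharp=1$, then $\Ind r$ is even.
\end{lemma}
\begin{proof}
The bilinear form $B(u,v)=\int u^tJv$ is skew and non-degenerate, and $B(Tu,v)=B(u,T^\sharp v)$. Replacing $r$ by $r^\sharp=r^{-1}$ if necessary, we can lift $r$ to an injective operator $T$ whose range $V$ is closed of codimension $k=|\Ind r|$. Then $T^\sharp T=1+K$ with $K=K^\sharp$ compact.

The operator $T$ maps $\ker(1+K)$ bijectively onto $V\cap V^\perp$, where $\perp$ refers to $B$. This space is the radical of the skew form $B$ on the $k$-dimensional space $V^\perp$. Hence $\dim\ker(1+K)\equiv k$ mod $2$.

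Let $W$ be the generalised eigenspace of $K$ for the value $-1$. Its Riesz projection is $\sharp$-invariant, so $B$ is non-degenerate on $W$ and $\dim W$ is even. The form $B(u,(1+K)v)$ on $W$ is skew and has radical $\ker(1+K)$. Hence $\dim\ker(1+K)$ is even.
\end{proof}

\begin{definition}
Suppose that $J^t=-J$. For $c=tt^\sharp$ with $t\in\Qq$ invertible we set $\Delta(c)=\Ind t$ mod $2$.
\end{definition}

This is a form of the mod $2$ index of Atiyah and Singer \cite{AS2}. Its description by factorisations is due to Schulz-Baldes \cite{SB}.

\subsection{The pairings with the Bott symbol}
Let $N=2^{d-1}$. The usual tensor products of Pauli matrices give anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_{2d-1}\in M_N(\C)$, of which the first $d$ are real and the others imaginary. The map
$$b(y)=y_0+i\sum_{k=1}^{2d-1}y_k\gamma_k,\qquad y\in S^{2d-1},$$
generates $\pi_{2d-1}(U(N))$ \cite{ABS}. Let
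$$J=(i\gamma_{d+1})\cdots(i\gamma_{2d-1}),\qquad\epsilon=(-1)^{d-1}.$$
Then $J$ is real orthogonal, $J^2=(-1)^{d(d-1)/2}$ and $J\gamma_kJ^{-1}=\epsilon\gamma_k^t$. Hence $b^\sharp=b^{\epsilon}$. If $d\equiv3$ mod $4$ then $J^t=-J$.

Choose an open ball $O\subset\R^d\times\{\omega:\omega_1>0\}$. Choose a map of degree one from $O$ to $S^{2d-1}$ which takes the value $(1,0,\dots,0)$ outside a compact subset. Let $u$ be its composition with $b$, extended by $1$. As $u-1$ and $\check u-1$ have disjoint supports,
$$a_0=u\,\check u$$
is an even unitary symbol.

\begin{lemma}\label{lem-Bott}
If $d$ is even then $\Ind\Op(a_0)=\pm2$. If $d\equiv3$ mod $4$ then $\Delta(\Op(a_0))=1$.
\end{lemma}
\begin{proof}
Let $t=\Op(u)$, so that $\Ind t=\pm1$ by \eqref{eq-AS}. By \eqref{eq-transp} we have $t^\sharp=\Op(\check u^{\epsilon})$, and therefore $\Op(a_0)=t\,(t^\sharp)^\epsilon$. For $\epsilon=-1$ this has index $2\,\Ind t$. For $\epsilon=1$ it is a trivialisation.
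\end{proof}

The Fourier multiplier $\mathrm{sign}(\xi_1)$ is an imaginary self-adjoint unitary which commutes with $\Op(a_0)$. It is the analogue of the spin symmetry of \cite{Kel}. For $d\equiv 3$ mod $4$, $\Delta$ is half the difference of the indices in its two sectors.

\subsection{The obstructions}

\begin{theorem}\label{thm-no}
Let $0<\alpha<1$. If $d$ is even, no Riesz basis of $L^2(\R^d)$ is a system of $\alpha$-molecules of order $d+2$. If $d\equiv3$ mod $4$, no Riesz basis of real valued functions is such a system.
\end{theorem}
\begin{proof}
Suppose that there is such a basis. By Proposition~\ref{prop-diag}, $\Op(a_0)$ is the class of the unitary $U\diag(a_0)U^*$ and so has index $0$. For even $d$ this contradicts Lemma~\ref{lem-Bott}.

Let $d\equiv3$ mod $4$ and let the $\psi_n$ be real. Then $S$ and $U$ intertwine the complex conjugations, so conjugation by $U$ commutes with $\sharp$. Each matrix $a_0(x_n,\ell_n)$ is unitary and $\sharp$-invariant. It has a unitary square root $w_n$ which is a polynomial in it, and hence $w_n^\sharp=w_n$. With $W=U\diag(w_n)U^*$ we obtain $\Op(a_0)=WW^\sharp$ in $\Qq$. As $W$ is unitary, $\Delta(\Op(a_0))=0$. This contradicts Lemma~\ref{lem-Bott}.
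\end{proof}

Complex curvelets are usually taken one-sided. By this we mean that, for all $n$ with $s_n$ large, $\hat\psi_n$ vanishes on a half space $\{\xi\cdot e_n<0\}$, where $e_n\in\ell_n$ is a unit vector.

\begin{cor}\label{cor-one}
In no dimension is there a Riesz basis of one-sided $\alpha$-molecules of order $d+2$.
\end{cor}
\begin{proof}
Split $I_{j,\ell}$ into two parts, according to which unit vector $e\in\ell$ is closer to $e_n$. For large $j$, on the support of $\hat\psi_n$,
$$\big|\xi/|\xi|-e\big|\lesssim\delta(\R\xi,\ell)+2^{-j(1-\alpha)}.$$
So the proof of Proposition~\ref{prop-diag} applies to all symbols, with diagonal entries $a(x_n,e)$. Thus $\Ind\Op(u)=0$, contrary to \eqref{eq-AS}.
\end{proof}

\section{Extra symmetries and the construction of bases}\label{sec-ex}

We now show that there are no other obstructions. In this section $\alpha=\frac12$, $d$ is odd, and the order $m\geq1$ is fixed. We realise $L^2(\R^d)$ as the kernel of a Dirac operator on phase space. An extra symmetry shows that this kernel is stably equivalent to a sum of cells, and non-amenability removes the stabilisation. The use of non-amenability goes back to Block and Weinberger \cite{BW}, and the use of a K\"ahler potential with bounded gradient to Gromov \cite{Gromov}.

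\subsection{Phase space as a tube domain}
Let $\Omega=\{x+iy\in\C^d:|y|<1\}$, $\rho(y)=1-|y|^2$ and $\varphi=-\log\rho$. We equip $\Omega$ with the metric
$$\varphi''(y)(dx,dx)+\varphi''(y)(dy,dy).$$
It is K\"ahler, with a constant multiple of $\varphi$ as potential, so the Laplacian of $\varphi$ is a positive constant.

To $w=x+iy$ we associate the parameter $\pi(w)=(s,\ell,x)$ with $s=1/\rho(y)$ and $y\in\ell$. For $y=0$ we have $A=1$, and the choice of $\ell$ is irrelevant. The map $\iota(z)=\bar z$ is an isometry and $\pi(\iota w)=\pi(w)$.

We call $z\mapsto A(z-w)$ the \emph{chart at $w$}. In it the potential reads
$$\varphi(y+A^{-1}\eta)=\varphi(y)-\log\big(1-2y\cdot\eta-s|A^{-1}\eta|^2\big),\qquad s|A^{-1}\eta|^2\leq|\eta|^2 .$$
The Hessian at $\eta=0$ has the eigenvalues $2$ and $4-2/s$. Hence there is a radius $r_0$ with the following property. On the ball of radius $r_0$ in the chart at $w$, each derivative of $\varphi$ of positive order is bounded independently of $w$, and the metric lies between $1$ and $5$ times the Euclidean one. In particular $\Omega$ is complete, has bounded geometry, and $|d\varphi|\lesssim1$.

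Since $\varphi''(y)\approx A^2$, Lemma~\ref{lem-change} applies to $\pi(w)$ and $\pi(w')$ whenever $w'$ lies in that ball. Let $\dist$ be the distance on $\Omega/\iota$. Iterating along a geodesic we find a number $\sigma>0$, depending only on $m$ and $d$, such that
\begin{equation}\label{eq-transport}
\|\psi\|_{m,\pi(w)}\lesssim e^{\sigma\,\dist(w,w')}\|\psi\|_{m,\pi(w')}.
\end{equation}

Let $X$ be a maximal $1$-separated subset of $\Omega/\iota$. We partition $\Omega$ into $\iota$-invariant Borel cells $U_a$, $a\in X$, such that $U_a$ lies between the preimages of the balls of radii $\frac12$ and $1$ about $a$. By bounded geometry $\vol(U_a)\approx1$, and there is a $\nu$ such that balls of radius $r$ contain $\lesssim e^{\nu r}$ points of $X$.

\begin{lemma}\label{lem-Hall}
Let $X'\subset X$ be such that all points of $X$ lie within a bounded distance of $X'$, and let $n\geq1$. Then there is an injection $X\times\{1,\dots,n\}\to X'$ which moves points by a bounded distance.
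\end{lemma}
\begin{proof}
Let $V\subset\Omega$ be a bounded Borel set and $V_r$ its $r$-neighbourhood. Let $\chi$ be a $1$-Lipschitz function with values in $[0,1]$ which is $1$ on $V$ and $0$ outside $V_1$. Integrating the Laplacian of $\varphi$ against $\chi$ gives
$$\vol(V)\lesssim\int|d\chi|\,|d\varphi|\lesssim\vol(V_1\setminus V).$$
Thus $\vol(V_r)\geq(1+c)^r\vol(V)$ for integers $r\geq0$ and some $c>0$. We apply this to unions of cells. For $r$ large enough, every finite $F\subset X$ then has at least $n|F|$ points of $X'$ within distance $r$. Hall's marriage theorem for locally finite graphs gives the injection.
\end{proof}

\subsection{The Dirac operator and its kernel}
Let $k\geq4m$ be an integer, to be chosen large. Constants may now depend on $k$, unless we say otherwise. Let $\Hh$ be the Hilbert space of functions $u:\Omega\to\Lambda\C^d$ with
$$\|u\|^2=\int|u|^2\rho^k\,dx\,dy,$$
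where the fibre metric is induced by the metric $\varphi''(y)^{-1}$ on covectors. This is the space of square integrable $(d,*)$-forms for the weight $e^{-k\varphi}$. Let $\Gamma$ be its grading by parity and $E=\frac12(1-\Gamma)$. We write $\chi_a$ for the projection onto the subspace $\Hh_a$ of forms supported in $U_a$, and $T_{ab}=\chi_aT\chi_b$.

With $\varepsilon_j$ the exterior multiplication by the $j$th basis covector, put
$$\bar\partial=\sum_j\varepsilon_j(\partial_{x_j}+i\partial_{y_j}),\qquad D=\bar\partial+\bar\partial^*.$$
As $\Omega$ is complete, $D$ is essentially self-adjoint on smooth forms of compact support. The Bochner--Kodaira--Nakano inequality states that $D^2\geq ck$ on forms of positive degree, with $c>0$ depending only on $d$ \cite[Ch.~VII, VIII]{Dem}. The non-zero spectrum of $D^2$ in degree $0$ is contained in its spectrum in degree $1$. Hence $\ker D$ is the space of holomorphic functions in $\Hh$, and the rest of the spectrum of $D$ satisfies $|\lambda|\geq g:=\sqrt{ck}$. Let $p$ be the projection onto $\ker D$.

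Let $W(\xi)=\int_{|y|<1}e^{-2y\cdot\xi}\rho(y)^kdy$. By Plancherel's theorem and the Paley--Wiener theorem for tubes \cite[Ch.~III]{SW},
$$(L\psi)(z)=(2\pi)^{-d/2}\int\hat\psi(\xi)\,W(\xi)^{-1/2}e^{iz\cdot\xi}d\xi$$
defines an isometry of $L^2(\R^d)$ onto $\ker D$. The real structure $(\rs u)(z)=\overline{u(\bar z)}$ commutes with $D$, $\Gamma$ and the $\chi_a$, and $L\bar\psi=\rs L\psi$.

\begin{lemma}\label{lem-kernel}
Uniformly in $a\in X$ we have $\|L^*u\|_{m,\pi(a)}\lesssim\|u\|$ for $u\in\Hh_a$, and $\|p_{aa}\|\gtrsim1$.
\end{lemma}
\begin{proof}
For $w=x+iy$ define $K_w$ by $\hat K_w=(2\pi)^{-d/2}e^{-ix\cdot\xi-y\cdot\xi}W^{-1/2}$, so that $L\psi(w)=\int\psi\overline{K_w}$. Let $\kappa=\frac k2+\frac{d+1}4\geq2m$. Since $\det A=s^{(d+1)/2}$, the profile of $K_w$ at $\pi(w)$ is $(2\pi)^{-d/2}s^{(k+d+1)/2}h$, where
$$h(\zeta)=s^{-\kappa}e^{-y\cdot\xi}\,W(\xi)^{-1/2},\qquad\xi=A\zeta .$$

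The function $W$ is a constant multiple of $r^{-(k+d/2)}I_{k+d/2}(2r)$, where $r=(\xi\cdot\xi)^{1/2}$ and $I$ is the modified Bessel function. The zeros of $I$ are imaginary, and its asymptotic expansion gives
\begin{equation}\label{eq-W}
|W|\approx|r|^{-2\kappa}e^{2\,\mathrm{Re}\,r}\qquad\text{for }|\arg r|\leq\tfrac\pi4,\ |r|\geq\tfrac12,
\end{equation}
also for complex $\xi$. Write $y=-|y|e$ with a unit vector $e\in\ell$, and let $\theta$ be the angle between $\xi\in\R^d$ and $e$. Since $1-|y|\approx1/s$,
$$\Phi:=|\xi|+y\cdot\xi\approx|\xi|(s^{-1}+\theta^2),\qquad\text{and so}\quad|\zeta|\lesssim\Phi .$$

We claim that, for a small $\varepsilon_0>0$, $h$ extends holomorphically to the ball of all $\zeta+\eta$ with $\eta\in\C^d$, $|\eta|\leq\varepsilon_0\tau(\zeta)$, and satisfies there
\begin{equation}\label{eq-h}
|h(\zeta+\eta)|\lesssim(\jp\xi/s)^\kappa e^{-\Phi/2}.
\end{equation}
For $|\xi|\leq1$ this is clear, because $|A\eta|\leq\sqrt2\varepsilon_0$ and $W$ does not vanish near the real unit ball.

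Let $|\xi|\geq1$, so that $|\eta|\leq\sqrt2\varepsilon_0|\xi|/s$. Write $A\eta=\eta_1\xi/|\xi|+\eta_2$ with $\eta_2\cdot\xi=0$. Then $|A\eta|\lesssim\varepsilon_0|\xi|$ and $|\eta_2|\lesssim(s\theta+s^{1/2})|\eta|$. The value of $r$ at $\xi+A\eta$ is $r'=|\xi|+\eta_1+O(|\eta_2|^2/|\xi|)$. Hence
$$r'+y\cdot(\xi+A\eta)-\Phi=A\big(\xi/|\xi|+y\big)\cdot\eta+O(|\eta_2|^2/|\xi|).$$
Now $|A(\xi/|\xi|+y)|\leq s\big|\cos\theta-|y|\big|+s^{1/2}\sin\theta\lesssim1+s\theta^2$. Both terms on the right are therefore $O(\varepsilon_0\Phi)$, and \eqref{eq-h} follows from \eqref{eq-W}.

As $\jp\xi/s\leq\tau(\zeta)\jp\zeta$, Cauchy's inequalities give
$$|\partial^\beta h(\zeta)|\lesssim\tau(\zeta)^{\kappa-|\beta|}\jp\zeta^\kappa e^{-c'|\zeta|}$$
with some $c'>0$. Thus $\|K_w\|_{m,\pi(w)}\lesssim s^{(k+d+1)/2}$.

For $u\in\Hh_a$ with component $u_0$ in degree $0$ we have $L^*u=\int u_0(w)K_w\,\rho^kdx\,dy$. On $U_a$ the scale $s$ is constant up to a bounded factor, and $\int_{U_a}\rho^kdx\,dy\approx s^{-(k+d+1)}$. The first assertion follows from \eqref{eq-transport} and the Cauchy--Schwarz inequality.

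For $|\zeta-e|\leq\frac12$ we have $\jp\xi\approx s$ and $\Phi\lesssim1$, so $h(\zeta)\gtrsim1$. Hence $\|K_w\|^2\gtrsim s^{k+d+1}$. Let $w$ lie over $a$ and let $F=LK_w/\|K_w\|$, a unit vector in $\ker D$. The mean value inequality in the chart at $w$ gives
$$\|K_w\|^2=|F(w)|^2\lesssim s^{k+d+1}\|\chi_aF\|^2.$$
So $\|p_{aa}\|=\|\chi_ap\|^2\gtrsim1$.
\end{proof}

\subsection{The extra symmetry}
This is the only place where we use that $d$ is odd.

\begin{lemma}\label{lem-Sigma}
There is a self-adjoint unitary $\Sigma$ on $\Hh$ with the following properties. It anticommutes with $\Gamma$, it commutes with all $\iota$-invariant functions, and $D\Sigma+\Sigma D$ is bounded. It commutes with $\rs$ if $d\equiv1$ mod $4$, and anticommutes with $\rs$ if $d\equiv3$ mod $4$.
\end{lemma}
\begin{proof}
For a real covector $v$ let $c(v)=\varepsilon(v)-\varepsilon(v)^*$ and $\hat c(v)=\varepsilon(v)+\varepsilon(v)^*$, the adjoint being taken in the fibre at $y$. Each $c(v)$ anticommutes with each $\hat c(v')$. Writing $c_j,\hat c_j$ for the values on the basis covectors, we have
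$$D=\sum_j\big(c_j\partial_{x_j}+i\hat c_j\partial_{y_j}\big)+\text{terms of order }0 .$$
Let $\Theta(y)=\hat c(v_1)\cdots\hat c(v_d)$, where $v_1,\dots,v_d$ is any positively oriented orthonormal basis of covectors at $y$. Then $\Theta$ is real and unitary, $\Theta(-y)=\Theta(y)$, and $\Theta^2=(-1)^{d(d-1)/2}$. Since $d$ is odd, $\Theta$ anticommutes with $\Gamma$ and the $c_j$, and commutes with the $\hat c_j$.

The unitary $(Iu)(z)=u(\bar z)$ commutes with $\partial_{x_j}$ and anticommutes with $\partial_{y_j}$. Hence $\Theta I$ anticommutes with the principal part of $D$. In the charts, the coefficients of $D$ and $\Theta$ are bounded together with their derivatives, and $\iota$ maps the chart at $w$ to the chart at $\iota w$. So the anticommutator of $\Theta I$ with $D$ is bounded. We take $\Sigma=\Theta I$ if $d\equiv1$ mod $4$, and $\Sigma=i\Theta I$ if $d\equiv3$ mod $4$.
\end{proof}

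For $d\equiv3$ mod $4$ this is an imaginary chiral symmetry in the sense of \cite{Kel}. It trivialises the complex class of $p$, but by Theorem~\ref{thm-no} the real class survives.

\subsection{Stable triviality of the kernel}
Let $\Bb$ be the Banach $*$-algebra of operators on $\Hh$ for which
$$\|T\|_\sigma=\max_{T'\in\{T,T^*\}}\ \sup_a\sum_be^{\sigma\,\dist(a,b)}\|T'_{ab}\|$$
is finite. For projections $P,Q$ in matrix algebras over $\Bb$ we write $P\sim Q$ if $P=v^*v$ and $Q=vv^*$ for a matrix $v$ over $\Bb$. \emph{If $d\equiv1$ mod $4$ we require in addition that $v$ commutes with $\rs$.} All projections and partial isometries constructed below then have this property.

If $P,Q\in\Bb$ are projections with $\|P-Q\|_\sigma<1$, then
\begin{equation}\label{eq-close}
V=\big(1+(Q-P)(2P-1)\big)\big(1-(P-Q)^2\big)^{-1/2}
\end{equation}
is a unitary in $\Bb$ with $VPV^*=Q$.

A \emph{cell projection} is a projection $e=\bigoplus_ae_a$, with $e_a$ acting on $\Hh_a$ and $\sup_a\operatorname{rank}e_a<\infty$, which commutes with $\Gamma$ and $\rs$. Cell projections form a directed set. The $T\in\Bb$ with $\lim_e\|T(1-e)\|_\sigma=0$ form a closed left ideal $\Jj$, and $\Jj E\subset\Jj$.

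\begin{prop}\label{prop-stable}
If $k$ is large enough, then $p\in\Bb$ and there is a cell projection $e$ with $p\oplus e\sim e$.
\end{prop}
\begin{proof}
Let $N=\sigma+\nu+1$. For a bounded real Lipschitz function $f$, the operator $e^fDe^{-f}-D$ has norm at most $c_0\|df\|_\infty$, with $c_0$ independent of $k$. Put $\mu=2c_0N$ and
$$H_t=\mu\Gamma+D+t\Sigma,\qquad t\geq0 .$$
We use the argument of Combes and Thomas \cite{CT}. Let $z$ have distance $\delta\geq\mu$ from the spectrum of $H_t$, and let $f$ be $\iota$-invariant with $\|df\|_\infty\leq N$. A Neumann series gives $\|e^f(H_t-z)^{-1}e^{-f}\|\leq2/\delta$. Taking for $f$ truncations of $N\dist(\cdot,b)$ we obtain
\begin{equation}\label{eq-CT}
\|((H_t-z)^{-1})_{ab}\|\leq C\delta^{-1}e^{-N\dist(a,b)},\qquad\|(H_t-z)^{-1}\|_\sigma\leq C\delta^{-1},
\end{equation}
with $C$ independent of $k$, $t$ and $z$.

Since $H_t^2=\mu^2+(D+t\Sigma)^2$, this applie to $z=0$. From $\Gamma H_t+H_t\Gamma=2\mu$ one checks that
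$$P_t=E+\mu H_t^{-1}$$
is a projection. By the resolvent identity it depends continuously on $t$ in $\Bb$. By Lemma~\ref{lem-Sigma}, $(D+t\Sigma)^2\geq t^2-C't$, so $P_t\to E$ in $\Bb$ as $t\to\infty$.

The spectrum of $H_0$ consists of the eigenvalue $\mu$, with eigenspace $\ker D$, and of a part in $\{|\lambda|\geq g\}$. For $g\geq8\mu$ the circle $|z|=g/2$ has distance at least $g/4$ from it, and
$$p=-\frac1{2\pi i}\oint(H_0-z)^{-1}dz,\qquad P_0-(E+p)=\frac\mu{2\pi i}\oint(H_0-z)^{-1}\frac{dz}z .$$
By \eqref{eq-CT} we get
\begin{equation}\label{eq-pdecay}
\|p_{ab}\|\lesssim e^{-N\dist(a,b)},
\end{equation}
and $\|P_0-(E+p)\|_\sigma\leq C\mu/g$. We fix $k$ so large that $g\geq8\mu$ and $C\mu/g<1$.

Next we show that $H_t^{-1}\in\Jj$. The interior elliptic estimate for $D$ holds in all charts with the same constant. By Rellich's theorem there is therefore, for each $\varepsilon'>0$, a cell projection $e$ with
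$$\|(1-e)u\|\leq\varepsilon'(\|Du\|+\|u\|).$$
So $H_t^{-1}(1-e)$ tends to $0$ in operator norm. By \eqref{eq-CT}, which is uniform in $e$, it also tends to $0$ in $\Bb$. It follows that $p=\mu\,pH_0^{-1}\in\Jj$ as well.

We can thus pass from $E+p$ to $E$ through finitely many projections in $E+\Jj$, consecutive ones being at distance less than $1$. The unitaries \eqref{eq-close} of these steps lie in $1+\Jj$. Their product $V\in1+\Jj$ satisfies $V(E+p)V^*=E$. For a cell projection $e$ we get
$$V(p+Ee)V^*=E-VE(1-e)V^* .$$
This tends to $Ee$, in the sense that the difference tends to $0$ in $\Bb$, because $(V-1)(1-e)\to0$. By \eqref{eq-close} again, $p+Ee\sim Ee$ for large $e$. Finally $p$ is orthogonal to $E$, and $Ee$ is a cell projection.
\end{proof}

\subsection{Removing the stabilisation}
We keep $k$ as in Proposition~\ref{prop-stable}. By Lemma~\ref{lem-kernel} there are $\rs$-invariant unit vectors $g_a\in\Hh_a$ with $\langle g_a,pg_a\rangle\gtrsim1$. For $X'\subset X$ let $q_{X'}$ be the projection onto the closed span of the $g_a$, $a\in X'$, and put $q=q_X$. We write $P\preceq Q$ if $P$ is equivalent to a subprojection of $Q$.

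\begin{lemma}\label{lem-absorb}
We have $q\oplus q\sim q$ and $q\preceq p$, and $e\preceq q$ for every cell projection $e$.
\end{lemma}
\begin{proof}
The range of each $e_a$ has an $\rs$-invariant orthonormal basis. The injections of Lemma~\ref{lem-Hall} thus define partial isometries in $\Bb$ which show that $e\preceq q$, and that $q\preceq q_{X'}$ for $X'$ as in that lemma. Together with the Schr\"oder--Bernstein construction they also give a bijection $X\times\{1,2\}\to X$ of bounded displacement. Hence $q\oplus q\sim q$.

Let $X'$ be a maximal $R$-separated subset of $X$, and let $\Lambda$ be the diagonal operator on the range of $q_{X'}$ with entries $\langle g_a,pg_a\rangle^{-1/2}$. Then $T=p\Lambda q_{X'}$ satisfies $T^*T=q_{X'}+K$, where $K=q_{X'}Kq_{X'}$ has vanishing diagonal. By \eqref{eq-pdecay}, $\|K\|_\sigma<1$ if $R$ is large. Then $T(1+K)^{-1/2}\in\Bb$ is a partial isometry which shows that $q_{X'}\preceq p$.
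\end{proof}

\begin{theorem}\label{thm-yes}
Let $d$ be odd and $m\geq1$. Then $L^2(\R^d)$ has an orthonormal basis which is a system of parabolic molecules of order $m$. If $d\equiv1$ mod $4$, the basis can be chosen to consist of real valued functions.
\end{theorem}
\begin{proof}
We calculate with equivalence classes of projections, as in \cite{Cuntz}. Let $e$ be as in Proposition~\ref{prop-stable}. By Lemma~\ref{lem-absorb} we can write $[q]=[e]+[e']$ and $[p]=[q]+[p']$. The first equation gives
$$[p]+[q]=[p]+[e]+[e']=[q].$$
The second gives
$$[p]+[q]=2[q]+[p']=[p].$$
So there is a $v\in\Bb$ with $v^*v=q$ and $vv^*=p$.

The operator $L^*v$ maps the range of $q$ unitarily onto $L^2(\R^d)$. Hence the functions
$$\psi_a=L^*vg_a,\qquad a\in X,$$
form an orthonormal basis. By \eqref{eq-transport} and Lemma~\ref{lem-kernel},
$$\|\psi_a\|_{m,\pi(a)}\lesssim\sum_be^{\sigma\,\dist(a,b)}\|L^*v_{ba}g_a\|_{m,\pi(b)}\lesssim\|v\|_\sigma ,$$
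uniformly in $a$. If $d\equiv1$ mod $4$ then $vg_a$ is $\rs$-invariant, so $\psi_a$ is real.
\end{proof}

\section{Tabular summary}

Table~\ref{tab} collects Theorems~\ref{thm-no} and~\ref{thm-yes} for parabolic molecules of a given order $m\geq d+2$. An entry ``yes'' means that there is an orthonormal basis, and an entry ``no'' that there is no Riesz basis. By Corollary~\ref{cor-one}, the bases which exist have to mix the frequencies $\xi$ and $-\xi$.

\begin{table}[h]
\caption{Existence of bases of parabolic molecules in $L^2(\R^d)$.}\label{tab}
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ mod $4$ & pairing with $a_0$ & symmetry $\Sigma$ & complex basis & real basis\\
\hline\hline
$0,\ 2$ & index $\pm2$ & -- & no & no\\
\hline
$1$ & index $0$ & real & yes & yes\\
\hline
$3$ & index $0$, $\Delta=1$ & imaginary & yes & no\\
\hline
\end{tabular}
\end{table}

\end{document}
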